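# Minimal homeomorphisms and the Jewett–Krieger theorem on manifolds of Euler characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed connected smooth manifold of positive dimension admits a minimal homeomorphism if and only if its Euler characteristic is zero. On each such manifold of dimension at least three, every non-periodic ergodic system is isomorphic to a minimal volume-preserving homeomorphism. In dimension at least four the homeomorphism can be chosen uniquely ergodic.

## 1. Introduction

The Jewett–Krieger theorem [J, K] says that every ergodic system has a strictly ergodic (that is, minimal and uniquely ergodic) topological model. Later results prescribe more of the model's dynamics: topological mixing [Le], or uniform rigidity when the system is rigid (Donoso and Shao [DS]). These models live on a Cantor set or on a compact set produced by the construction. We ask whether the space can be prescribed to be a given manifold. This involves two open problems.

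**Which systems have minimal or strictly ergodic models on manifolds?** Lind and Thouvenot [LT] realized all ergodic systems of finite entropy by homeomorphisms of $\mathbb T^2$, and Chandgotia and Meyerovitch [CM] removed the entropy restriction. Neither result gives minimality or unique ergodicity. Béguin, Crovisier and Le Roux [BCL1, BCL2] obtained strictly ergodic models for ergodic extensions of systems that already have one. In particular they realized on $\mathbb T^2$ every ergodic system with an irrational eigenvalue. Their method needs such a factor.

**Which closed manifolds admit a minimal homeomorphism?** By Fuller's theorem [F], every homeomorphism of a closed manifold with $\chi\ne0$ has a periodic point. Fathi and Herman [FH], following Anosov and Katok [AK], constructed strictly ergodic diffeomorphisms on manifolds with a locally free circle action. Further examples come from minimal flows such as horocycle flows. The general question has remained open above dimension two; see [BČF], and [GMP, §7] for the known three-dimensional examples.

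**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension $d\ge3$ with $\chi(M)=0$, and let $\mathrm{vol}$ be a normalized Riemannian volume. Let $T$ be an ergodic automorphism of a nonatomic standard probability space $(X,\mu)$.*

1. *There is a minimal volume-preserving homeomorphism $F$ of $M$ such that $(M,\mathrm{vol},F)$ is isomorphic to $(X,\mu,T)$.*
2. *If $d\ge4$, or if $M$ is a principal circle bundle over a surface, then $F$ can be chosen uniquely ergodic.*

**Corollary B.** *A closed connected smooth manifold of positive dimension admits a minimal homeomorphism if and only if its Euler characteristic is zero.*

The corollary follows from Theorem A, Fuller's theorem, and the known examples on the circle, the torus and the Klein bottle [P].

Thus every closed connected 3-manifold has a minimal homeomorphism, and every Bernoulli shift has a strictly ergodic model on $S^3$. Theorem A cannot hold for diffeomorphisms, since $T$ may have infinite entropy. We do not prove unique ergodicity on general 3-manifolds, and we do not treat models on surfaces.

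**Method.** We first construct a diffeomorphism, called a *seed*, whose orbits all converge to finitely many circles. These circles can be moved through any open set by conjugations that barely change the map. We then copy names of $T$ onto Rokhlin towers in one circle and pass to a limit. Sections 2–3 turn a seed into a model, and Sections 4–6 construct seeds.

Copying names with slow transitions is the method of [DS]. Conjugacies that commute with the map along a tower come from [AK] and from the Denjoy–Rees technique [BCL1]. The seeds use a variant of Wilson's mirror-symmetric plugs [W].

## 2. Seeds and excursions

Throughout, $d\ge3$, the metric on $M$ has diameter at most $1$, and $\mathbb T=\mathbb R/\mathbb Z$. Diffeomorphisms are $C^1$ unless stated otherwise. For a finite sequence $w=(y_j)$ with $|w|$ terms and probability measures $\nu,\nu'$, put
$$\Delta(w,\nu)=\sup_g\Big|\sum_j\big(g(y_j)-\nu(g)\big)\Big|,\qquad \operatorname{dist}(\nu,\nu')=\sup_g|\nu(g)-\nu'(g)|,$$
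where $g$ ranges over the 1-Lipschitz functions. Then $\Delta(w,\nu)\le|w|$, and $\Delta$ is subadditive under concatenation.

A path $\gamma:[0,1]\to M$ is *tame* for $f$ if the family $\{f^j\circ\gamma\}_{j\in\mathbb Z}$ is equicontinuous.

**Definition.** A diffeomorphism $f$ is a *seed* if there are an irrational $\alpha$ and disjoint $C^1$-embedded circles $C_i=c_i(\mathbb T)$, $0\le i\le m$, with $fc_i(t)=c_i(t+\alpha)$, such that:

- **(S1)** every forward orbit converges to one of the circles;
- **(S2)** the only nonempty closed invariant set that contains every tame path it meets is $M$.

A seed has no periodic points. Its ergodic measures are $\lambda_i=(c_i)_*\mathrm{Leb}$. A conjugate $hfh^{-1}$ is a seed with circles $hc_i$.

A *neighbourhood of $f$* is an open set $\mathcal O\subset M\times M$ containing the graph of $f$. An *$\mathcal O$-chain* is a sequence with all $(y_j,y_{j+1})\in\mathcal O$. A compact set $A$ is *small* if $f^{-1}A\times A\subset\mathcal O$. Every compact set of sufficiently small diameter is small.

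An *excursion of length $n$* for $(f,\mathcal O)$ consists of a path $\gamma$ and parameters
$$0=s_0<s_1\le\dots\le s_k\ge\dots\ge s_{n-1}>s_n=0,\qquad s_1=s_{n-1},$$
such that $f^j\gamma([s_{j-1},s_j])$ is small for $1\le j\le n$. Here endpoints of intervals may come in either order. Its *port* is $\gamma([0,s_1])$. Its *trace* is the $\mathcal O$-chain $y_j=f^j\gamma(s_j)$, $0<j<n$.

**Lemma 1.** *Let $f$ be a seed and $\mathcal O$ a neighbourhood of $f$. Let $I_1,\dots,I_r$ be closed arcs or points in one of the circles, with $I_a$ contained in the port of an excursion of length $n_a$ and trace $(y^a_j)$. Suppose the sets $f^jI_a$, $0\le j\le n_a$, are pairwise disjoint. Let $Z\subset\bigcup C_i$ be closed and disjoint from all $f^jI_a$ with $0<j<n_a$.*

*For every $\eta>0$ there is a diffeomorphism $h$, equal to the identity on $Z$, such that $f_1=hfh^{-1}$ satisfies:*

1. *the graph of $f_1$ lies in $\mathcal O$;*
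2. *$h(f^jI_a)$ lies within $\eta$ of $y_j^a$ for $0<j<n_a$;*
3. *along every $f_1$-orbit, $f_1=f$ outside a family of disjoint segments, called passages. Each passage has $n_a+1$ terms for some $a$ and splits into at most five pieces. Each piece is an $f$-orbit segment or is termwise $\eta$-close to a segment of $(y_j^a)$.*

*Proof.* Replace the initial part $\gamma_a|[0,s_1]$ by a path in the port that first runs once through $I_a$ and then goes to $\gamma_a(s_1)$.

After an arbitrarily small perturbation fixing the $I_a$, we may assume that the $\gamma_a$ are embedded $C^1$ arcs, that $\gamma_a$ meets the circles only in $I_a$, and that the arcs $f^j\gamma_a$, $0\le j\le n_a$, are pairwise disjoint. This is general position. Let each arc leave its circle along a very short segment. Cut the remainder into pieces so short that each is disjoint from its own relevant iterates, which is possible because $f$ has no periodic points. Then perturb the pieces successively to miss finitely many $C^1$ curves, using $d\ge3$.

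Fix $a$ and drop the index. Let $0=\sigma_0<\dots<\sigma_q$ be the values of the $s_j$. Choose thin open balls $U_l\supset\gamma([\sigma_{l-1},\sigma_l])$ for $1\le l\le q$, and a tiny ball $U_{q+1}\ni\gamma(\sigma_q)$. Arrange that only consecutive balls meet, and that $U_l\cap U_{l+1}$ is a tiny neighbourhood of $\gamma(\sigma_l)$.

Put $k_0=\mathrm{id}$ and $k_l=g_lk_{l-1}$, where $g_l$ is a diffeomorphism supported in $U_l$ that sends $k_{l-1}I$ into $U_l\cap U_{l+1}$. Write $U=\bigcup U_l$ and $s_j=\sigma_{l(j)}$. For thin enough balls the sets $f^jU$, over all $a$ and $0\le j\le n_a$, are disjoint. Define
$$h=f^jk_{l(j)}f^{-j}\quad\text{on }f^jU,$$
and $h=\mathrm{id}$ elsewhere. Then $h$ fixes $Z$ and satisfies (2).

On $f^{j-1}U$, $1\le j\le n$, we have
$$f_1=\big(f^jk_{l(j)}k_{l(j-1)}^{-1}f^{-j}\big)\circ f.$$
The map in brackets is supported in a thin neighbourhood of the small set $f^j\gamma([s_{j-1},s_j])$. Elsewhere $f_1=f$. This gives (1).

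The passages are the sequences $(f^jk_{l(j)}z)_{0\le j\le n}$ with $z\in U$. As $l$ increases, $k_lz$ is first equal to $z$, then lies in $U_l\cap U_{l+1}$ for a range of $l$, and then is constant. Indeed, once it lies in $U_l\setminus U_{l+1}$, no later $g_{l'}$ moves it. Since $l(j)$ increases and then decreases, (3) follows. ∎

**Lemma 2.** *Let $f$ be a seed, $\mathcal O$ a neighbourhood of $f$, $U$ a nonempty open set and $\varepsilon>0$. For each $i$ there is a diffeomorphism $h$ such that $hfh^{-1}$ has graph in $\mathcal O$ and $hC_i$ meets $U$. Moreover $h$ is the identity on the other circles, and on $C_i$ outside a closed set of $\lambda_i$-measure less than $\varepsilon$.*

*Proof.* Call $h$ admissible if it satisfies the last sentence. Let $E$ be the set of $x$ for which there are admissible $h_k$ such that $f_k=h_kfh_k^{-1}\to f$ uniformly and $d(x,h_kC_i)\to0$. The set $E$ is closed and invariant, and it contains $C_i$. It suffices to prove $E=M$. By (S2), we need only show that a tame path $\gamma$ starting in $E$ ends in $E$.

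Fix any neighbourhood $\mathcal O'$ of $f$. By tameness there is $K$ such that all the sets $f^j\gamma([l/K,(l+1)/K])$ are small for $\mathcal O'$. Take $h_k$ as above for $x=\gamma(0)$. Modify $\gamma|[0,1/K]$ by prefixing a short path from a point of $h_kC_i$, and call the result $\gamma_k$.

For large $k$, the path $f_k^{-K}\gamma_k$ with parameters $s_j=1-|j-K|/K$ is an excursion of length $2K$ for $(f_k,\mathcal O')$. Its trace has $y_K=\gamma(1)$. Apply Lemma 1 to its initial point, taking for $Z$ the union of the circles minus tiny neighbourhoods of the intermediate iterates of that point. The composite conjugacy is still admissible and brings $C_i$ arbitrarily close to $\gamma(1)$. Hence $\gamma(1)\in E$. ∎

Say that $C_i$ *feeds* $C_k$ if, for every neighbourhood $\mathcal O$ and every $\varepsilon>0$, there is $n>1/\varepsilon$ with the following property: every sufficiently short arc of $C_i$ lies in the port of an excursion of length $n$ whose trace $w$ has $\Delta(w,\lambda_k)<\varepsilon n$. A seed is *balanced* if its circles can be ordered, starting with $C_0$, so that each subsequent circle feeds an earlier one. These notions are invariant under conjugation.

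**Lemma 3.** *If $f$ is a balanced seed, then for every neighbourhood $\mathcal O$ and every $\varepsilon>0$ there is $h$, equal to the identity on $C_0$, such that $hfh^{-1}$ has graph in $\mathcal O$ and $\operatorname{dist}(h_*\lambda_i,\lambda_0)<\varepsilon$ for all $i$.*

*Proof.* Suppose $C_i$ feeds $C_k$, and take $n$ for a small tolerance $\delta$. Cover all but measure $\delta$ of $C_i$ by a Rokhlin tower with levels $0,\dots,n$ whose base is a finite disjoint union of short closed arcs. Lemma 1 gives a conjugacy that fixes the other circles and moves $\lambda_i$ to within $O(\delta)$ of $\lambda_k$. Do this for the circles in order, each time for the current seed. ∎

## 3. From a seed to a model

**Theorem 4.** *If $M$ has a seed, then conclusion (1) of Theorem A holds. If the seed is balanced, $F$ can be chosen uniquely ergodic.*

A *stage* consists of:

- a seed $f$ and a neighbourhood $\mathcal O$ of $f$;
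- numbers $0<\varepsilon\le1/100$ and $\vartheta>0$, a probability measure $\nu$ on $M$, and an open set $U$;
- a measurable map $\psi:X\to M$ with finite range;
- an integer $B>1/\varepsilon$ and a Rokhlin tower $D,TD,\dots,T^BD$ of measure greater than $1-\varepsilon$;
- a finite set $\mathcal W$ of excursions of length $B$.

We require two properties.

**(a)** There is $\kappa>0$ such that, for every $x\in D$ and every arc $I\subset\mathbb T$ of length at most $\kappa$, some member of $\mathcal W$ has $c_0(I)$ in its port and has $y_j=\psi(T^jx)$ for $\varepsilon B\le j\le(1-\varepsilon)B$.

**(b)** If $v$ is a segment of an $f$-orbit or of a trace from $\mathcal W$, and $|v|\le B+1$, then $\Delta(v,\nu)<\vartheta B$. If also $|v|\ge B/5$, then $v$ meets $U$.

Every seed belongs to a stage with $\mathcal O=M\times M$, $U=M$, $\vartheta=2$, $\varepsilon=1/100$ and $\psi$ equal to a constant $y$. Use one path that runs around $C_0$ and then through the points $f^{-j}y$.

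**Proposition 5.** *Given a stage, a nonempty open set $U'$, a finite partition $\mathcal P$ of $X$, and $\varepsilon',\eta\in(0,\varepsilon]$, there is a new stage, with data $f',\mathcal O',\psi',U',\varepsilon',\vartheta',\dots$ and $f'$ conjugate to $f$, such that:*

1. *$\overline{\mathcal O'}\subset\mathcal O$, and all horizontal and vertical sections of $\overline{\mathcal O'}$ have diameter less than $\varepsilon$;*
2. *for some $N$, every $\mathcal O'$-chain $v$ with $N$ terms meets $U$ and has $\Delta(v,\nu)<8\vartheta N$;*
3. *on a set $Y$ with $\mu(Y)>1-13\varepsilon$, we have $d(\psi',\psi)<\eta$, and the value of $\psi'$ determines the atom of $\mathcal P$;*
4. *$\vartheta'=20\varepsilon$ if $f$ is balanced, and $\vartheta'=2$ otherwise.*

*Proof.* **Step 1: make $C_0$ meet $U'$.** By Lemma 2, replace $f$ by a nearby conjugate whose zeroth circle $c$ meets $U'$ and agrees with $c_0$ outside a closed set $\Xi\subset\mathbb T$ of measure less than $\varepsilon/(B+1)$. If the change is small enough, the members of $\mathcal W$ remain excursions, their traces move by less than $\eta/2$, and (b) persists. Fix a closed neighbourhood $\Xi^+$ of $\Xi$, still of measure less than $\varepsilon/(B+1)$.

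**Step 2: copy names.** Put $\nu'=\psi_*\mu$. The *name* of $x$ records, for $0\le j<N$, the value $\psi(T^jx)$, the $\mathcal P$-atom of $T^jx$, and whether $T^jx\in D$. A *block* of the name is an interval $[p,p+B]\subset[\varepsilon N,N-1]$ with $T^px\in D$. Its *core* is $[p+\varepsilon B,\,p+(1-\varepsilon)B]$.

Let $G$ be the set of $x$ for which at least $(1-6\varepsilon)N$ times lie in cores and $\Delta((\psi T^jx)_{0\le j<N},\nu')<\varepsilon N$. By the ergodic theorem and unique ergodicity of the rotation, we can choose $N>39B$ so that:

- $\mu(G)>1-\varepsilon$;
- every rotation orbit segment with $N$ terms visits $\Xi^+$ fewer than $\varepsilon N/(B+1)$ times;
- every sequence $(c(t+j\alpha))_{0\le j\le\varepsilon N}$ meets $U'$;
- $2/N<\varepsilon/2$.

Choose finitely many closed arcs $J\subset\mathbb T$ such that the sets $J+j\alpha$, $-1\le j\le N$, are pairwise disjoint and levels $0,\dots,N-1$ have total measure greater than $1-\varepsilon$. Take the arcs shorter than $\kappa$ and than the distance from $\Xi$ to $\mathbb T\setminus\Xi^+$. Take them also so short that every $c(J+j\alpha)$ is small and has diameter less than $\varepsilon$.

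Divide each $J$ into five equal parts. In the interior of each part choose disjoint closed arcs $I$, one for each name occurring in $G$, covering all but a proportion $\varepsilon$ of that part.

Suppose $I$ carries the name of $x$. For each block $[p,p+B]$ of this name with $(I+p\alpha)\cap\Xi=\emptyset$, assign to $c(I+p\alpha)$ the excursion that (a) provides for $T^px$. The omitted blocks contain at most $\varepsilon N$ times.

Apply Lemma 1 to all these arcs, fixing levels $-1,\dots,\lfloor\varepsilon N\rfloor$, $N-1$ and $N$. Use a precision less than $\eta/2$, and so small that (b) holds for all sequences that close to segments of traces. Write $f_1=hfh^{-1}$ and $c'=hc$.

For $t\in I$, call $w=(c'(t+j\alpha))_{0\le j<N}$ a *painted column*. It meets $U'$, and it is $\eta$-close to $(\psi T^jx)$ at no fewer than $(1-7\varepsilon)N$ times. Painted columns cover all but measure $2\varepsilon$ of the circle. Therefore
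$$\Delta(w,\nu')\le9\varepsilon N,\qquad \operatorname{dist}(c'_*\mathrm{Leb},\nu')\le11\varepsilon.\tag{3.1}$$

**Step 3: choose $\mathcal O'$.** Let $\Gamma$ be the union of the graph of $f_1$ with all the sets
$$c'(J-\alpha)\times c'(J),\qquad c'(J+(N-1)\alpha)\times c'(J+N\alpha).$$
Since $c'=c$ on these levels, $\Gamma$ is a compact subset of $\mathcal O$ whose sections have diameter less than $\varepsilon$.

A $\Gamma$-chain follows $f_1$ except for jumps landing in level $0$ or level $N$. After landing in level $0$, it follows $f_1$ for $N-1$ steps. Between two landings in level $N$, it traverses the whole tower. So a chain with $N$ terms consists of at most three $f_1$-orbit segments.

An $f_1$-orbit segment with $\ell$ terms meets at most $\ell/B+2$ passages. By Lemma 1(3), it splits into at most $7\ell/B+13$ pieces to which (b) applies. Hence a $\Gamma$-chain $v$ with $N$ terms has
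$$\Delta(v,\nu)\le\vartheta(7N+39B)<8\vartheta N.$$
One of its orbit segments has at least $13B$ terms. That segment contains a full passage or $B+1$ consecutive terms outside passages, so it meets $U$.

By compactness, a sufficiently small open neighbourhood $\mathcal O'$ of $\Gamma$ satisfies (1) and (2).

**Step 4: adjust the other circles.** Working within $\mathcal O'$, apply Lemma 3 to $f_1$ if it is balanced. Then apply Lemma 2 to each circle other than the zeroth. We obtain a seed $f'$ with zeroth circle $c'$, all of whose circles meet $U'$. In the balanced case we can arrange, by (3.1), that all its invariant measures lie within $12\varepsilon$ of $\nu'$.

By (S1) and compactness, there is $L$ such that every $f'$-orbit segment with $L$ terms meets $U'$. In the balanced case we may also assume that every $f'$-orbit segment satisfies
$$\Delta(v,\nu')\le13\varepsilon|v|+L.\tag{3.2}$$

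**Step 5: define $\psi'$.** Let $B'$ be very large. Let $\Pi$ be the set of times $p$ such that $p\alpha$ lies in some $J$ and $[p,p+N]\subset(\varepsilon'B',(1-\varepsilon')B')$. The intervals $[p,p+N)$, $p\in\Pi$, are disjoint and cover a proportion greater than $1-4\varepsilon$ of $\{0,\dots,B'\}$.

The strong Rokhlin lemma [S] allows the base of a tower to be independent of a given finite partition. Choose a tower $D',\dots,T^{B'}D'$ of measure greater than $1-\varepsilon'$ with $D'$ independent of each $T^{-p}G$, $p\in\Pi$.

For $x\in D'$ and $p\in\Pi$, take the arc $I$ that lies in the same fifth of $J$ as $p\alpha$ and carries the name of $T^px$. If $T^px\notin G$, use a fixed name from $G$ instead. Let $u_p$ be the displacement within $J$ from $p\alpha$ to the midpoint of $I$. Put $u_j=u_p$ for $p\le j<p+N$, and $u_j=0$ at all other times. Define
$$\psi'(T^jx)=c'(j\alpha+u_j),\qquad0\le j\le B',$$
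and let $\psi'$ be constant off the tower.

Let $Y$ consist of the points $T^jx$ with $p\le j<p+N$ and $T^px\in G$ at which $\psi'$ is $\eta$-close to $\psi$. Then
$$\mu(Y)\ge(1-\varepsilon')(1-4\varepsilon)(1-\varepsilon)(1-7\varepsilon)>1-13\varepsilon.$$
On $Y$, the value of $\psi'$ determines $I$ and $j-p$, hence the $\mathcal P$-atom. This proves (3).

**Step 6: define the new excursions.** For $(f',\mathcal O')$, the arcs $c'(J)$ and $c'(J+N\alpha)$ are small. So is the $c'$-image of every arc of length at most some $\delta>0$.

Fix $x\in D'$, and fix $t$ in a finite $\delta/4$-dense subset of $[0,1]$. We use a path $c'\circ\xi$ with $\xi$ real-valued. Its $j$th iterate is $c'(\xi+j\alpha)$. Construct $\xi$ and the parameters $s_j$ step by step.

- At step $1$, sweep out $[t-\delta/2,t+\delta/2]$. This gives the port.
- Move to $0$ in increments of size at most $\delta$.
- For each $p\in\Pi$, extend the path from $0$ to $u_p$ at step $p$, and extend it back to $0$ at step $p+N$. At other steps keep $s_j$ constant.

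So far $s_j$ is nondecreasing. After time $(1-\varepsilon')B'$ we decrease it. Let $J_*$ be a longest base arc and put $\rho=|J_*|/5$. All the detours of the third item lie in $[-\rho,\rho]$. Wait until $j\alpha+[-\rho,\rho]\subset J_*$, and retract them all in that one step. Then retract the second item in increments of size at most $\delta$. Retract the port at step $B'$.

The initial movement, the wait and the incremental retraction take a time bounded independently of $B'$. For large $B'$ we therefore obtain finitely many excursions satisfying (a).

Their traces consist of painted columns and at most $4\varepsilon(B'+1)$ other terms. By (3.1), every segment $v$ of a trace has $\Delta(v,\nu')\le13\varepsilon(B'+1)+2N<20\varepsilon B'$. If $|v|\ge B'/5$, it contains a painted column and so meets $U'$. For $f'$-orbits, (b) follows from Step 4; the bound with $\vartheta'=2$ is automatic. ∎

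*Proof of Theorem 4.* Iterate Proposition 5 with $\varepsilon_n=2^{-n}/100$, with sets $U_n$ running through a base of $M$, and with increasing partitions $\mathcal P_n$ that separate points. Let $\delta_k$ be the least distance between distinct values of $\psi_k$, or $1$ if $\psi_k$ is constant. In passing from stage $n$ to stage $n+1$, take $\eta_n\le\varepsilon_n\min_{k\le n}\delta_k$.

By (1), all sections of $\bigcap_n\overline{\mathcal O_n}$ are singletons, so this set is the graph of a homeomorphism $F$. Every $F$-orbit is an $\mathcal O_n$-chain for every $n$. By (2), $F$ is minimal and all its invariant measures lie within $8\vartheta_n$ of $\nu_n$. In the balanced case $\vartheta_n\to0$, so $F$ is uniquely ergodic.

By Borel–Cantelli, almost every $x$ lies in $Y_n$ for all large $n$. For such $x$ the sequence $\psi_n(x)$ has a limit $\psi(x)$, and $d(\psi(x),\psi_n(x))<\delta_n/2$ for large $n$. If two such points have the same image under $\psi$, they have the same image under $\psi_{n+1}$ for all large $n$. By (3) they lie in the same $\mathcal P_n$-atom, so they coincide.

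By (a), $(\psi_nx,\psi_nTx)\in\mathcal O_n$ outside a set of measure $O(\varepsilon_n)$. Hence $\psi T=F\psi$ almost everywhere. By the Lusin–Souslin theorem, $\psi$ is an isomorphism onto $(M,\psi_*\mu,F)$.

The measure $\psi_*\mu$ is nonatomic and, by minimality, has full support. The Oxtoby–Ulam theorem [OU] gives a homeomorphism of $M$ carrying any such probability measure to $\mathrm{vol}$. Conjugate $F$ by it. ∎

## 4. From vector fields to seeds

Let $V$ be a smooth vector field on $M$. Coordinates in this section are at least $C^3$.

A *plate* is a compact hypersurface $K$ transverse to $V$, with coordinates $(\theta,y)$ on a slightly larger hypersurface that identify $K$ with $\mathbb T\times Q$, where $Q\subset\mathbb R^{d-2}$ is a smooth convex body. A *sink* is a circle of zeros of $V$ with a neighbourhood $\mathbb T\times\mathbb R^{d-1}$ in which $V$ is a field on the second factor with an asymptotically stable zero. In both cases we call $\theta\in\mathbb T$ the angle.

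Fix finitely many disjoint plates and sinks, called *terminals*, and let $M^\circ$ be their complement. A *leg* is a maximal orbit segment of $V$ in $M^\circ$. We assume that every leg starts on a plate, and either ends on a plate or converges to a sink.

A *slide* is a path in $M^\circ$ along which the backward hitting time of the plates is continuous, and the forward hitting time is either finite and continuous or identically infinite.

A *tube* is a continuous family of legs starting from a set $\mathbb T\times D$ in the interior of a plate, where $D$ is a closed $(d-2)$-disc, whose holonomy has the form $(\theta,y)\mapsto(\pm\theta,g(y))$. The holonomy is taken to the final plate, or to a rotation-invariant transversal near the sink. The tube is *reversing* if the sign is minus.

Fix finitely many disjoint tubes, with at least one incident to each terminal. A set $E\subset M^\circ$ is *saturated* if:

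- it is closed in $M^\circ$ and is a union of legs;
- it contains every slide that it meets;
- whenever it contains a leg incident to a terminal, it contains all the chosen tubes incident to that terminal.

**Proposition 6.** *If $M^\circ$ is the only nonempty saturated set, then $M$ has a seed. Its circles are the sinks and two circles $K^{\rm in},K^{\rm out}$ for each plate $K$. If a chosen reversing tube runs from a plate $K$ to a plate $L$, then $K^{\rm out}$ and $L^{\rm in}$ feed each other.*

*Proof.* **Splitting the plates.** Around each plate take a thin flow box with coordinates $(\theta,y,z)$, $|z|<3$. The plate is $\mathbb T\times Q\times\{0\}$, and $V$ is a constant multiple of $\partial_z$. Around each sink take a small forward-invariant, rotation-invariant neighbourhood. Choose these *boxes* disjoint, and so that each tube meets them only at its two ends. In a box, we call the coordinates other than $\theta$ the *base*.

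In the base of a plate box, stretch $Q\times\{0\}$ vertically into $Q\times[-1,1]$. This identifies the two complements by a homeomorphism that preserves vertical lines and is the identity near the boundary.

Next collapse the convex sets $Q\times\{-1\}$ and $Q\times\{1\}$ to points. Use a map that is a diffeomorphism off these sets, is the identity near the boundary, and commutes with $z\mapsto-z$. The circles over the two points are $K^{\rm in}$ and $K^{\rm out}$.

Pushing the vertical field forward gives a field $V_0$ on the complement of all the circles. The set $\mathbb T\times Q\times(-1,1)$ becomes a family of orbits from $K^{\rm in}$ to $K^{\rm out}$, which we call an *internal spindle*. Each chosen tube also becomes a family of orbits between two circles, which we likewise call a *spindle*. We have an embedding $\Theta_0:M^\circ\to M$ taking legs onto $V_0$-orbits. Its image is the complement of the circles and the internal spindles.

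**Inserting a counterflow.** Each spindle has coordinates $(\theta,y,\zeta)\in\mathbb T\times\{|y|\le4\}\times\mathbb R$ in which $V_0$ is a positive multiple of $\partial_\zeta$. Near either end, $(y,\zeta)$ depends only on the base, and $\theta$ is the angle of the box up to sign.

Write $r=|y|$, and replace $\partial_\zeta$ by
$$a(r)\partial_r+b(r)\partial_\zeta.\tag{4.1}$$
Here $a\ge0$ is smooth and is positive exactly on $(1,2)\cup(2,3)$. The smooth function $b$ equals $1$ near $[0,1]\cup[3,4]$, equals $-1$ near $2$, and has exactly one zero in each of $(1,2)$ and $(2,3)$. Adjust the positive factor on a compact part of the interior of the spindle so that it is independent of $\theta$ for $r\le3$. Call the new field $V_1$.

Orbits with $1<r<2$ rise and then fall, and tend to the lower circle in both time directions. Orbits with $2<r<3$ tend to the upper circle in both directions. All other orbits in the spindle are vertical.

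**Adding rotation.** Fix an irrational $\alpha$, and put
$$V_2=\beta V_1+\omega\,\partial_\theta.$$
In each box $\beta$ and $\omega$ are functions of the base. Near the boundaries of the boxes and outside them, $\beta=1$ and $\omega=0$.

The function $\beta$ is positive off the circles, and vanishes on them so fast that $\beta V_1$ extends by zero to a $C^1$ field. The function $\omega$ equals $\alpha$ near each $K^{\rm in}$ and each sink, and $-\alpha$ near each $K^{\rm out}$. In plate boxes take $\beta$ even and $\omega$ odd in $z$.

By this symmetry, an orbit passing all the way through a plate box has total rotation zero. We can therefore compose $\Theta_0$ with the accumulated rotation along orbits in the boxes. This gives an embedding $\Theta$ with the same image, taking tubes onto their spindles and all other legs onto $V_2$-orbits.

In the spindle of a reversing tube between plates, the angular velocity is $-\alpha$ at both ends in the spindle's coordinates. Alter it on a compact part of the interior so that it equals $-\alpha$ throughout $\{r\le3\}$.

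Let $f$ be the time-one map of $V_2$. It satisfies (S1), after parametrizing each $K^{\rm out}$ by $-\theta$.

**Proof of (S2).** Near each circle, $\theta$ advances at constant speed. Hence a path is tame whenever its iterates converge uniformly to a circle in each time direction. Flow segments are also tame. Let $A$ be a nonempty closed invariant set containing every tame path it meets. It is flow-invariant and contains a circle.

We claim that $A$ contains every closed spindle that it meets. It certainly contains one end circle, say the lower one. For $1<|y|<2$, consider the path
$$\zeta\mapsto(\theta,y,\zeta),\qquad-\infty\le\zeta\le\zeta_0,$$
which starts on that circle. The base orbits through its points are vertical translates of one another. Those with very negative $\zeta$ stay close to the circle for all time, and the remaining compact family converges to it uniformly in both directions. So the path is tame.

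Thus $A$ contains $\{1\le r\le2\}$ and, being closed, the upper circle. In the same way it contains $\{2\le r\le3\}$. Paths in $\{r\le1\}$ and in $\{r\ge3\}$ are tame. This proves the claim.

Put $E=\Theta^{-1}(A)$. It is closed in $M^\circ$. By the claim it is a nonempty union of legs, and it satisfies the third condition of saturation, since the internal spindles join $K^{\rm in}$ to $K^{\rm out}$.

Suppose a slide meets $E$. All its legs have the same terminals, so every chosen tube that it meets lies in $E$. On any closed subinterval avoiding the interiors of the tubes, its $\Theta$-image is tame. So the whole slide lies in $E$.

Hence $E$ is saturated, $E=M^\circ$, and $A=M$.

**Feeding.** Consider the spindle of a reversing tube. Take $H$ so large that $\{\zeta\le-H\}$ and $\{\zeta\ge H\}$ lie very close to the end circles. Fix a base orbit in $1<r<2$, and let $O_u$ be its vertical translate with highest point at height $u$.

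The time $\tau(u)$ that $O_u$ spends above height $-H$ is continuous in $u$ and tends to infinity as $u\to\infty$. The time it spends in $\{|\zeta|\le H\}$ is bounded independently of $u$. For a large integer $n$, let $u_*$ be the first $u$ with $\tau(u)=n$.

Let $q(u)$ be the highest point of $O_u$ if $u\le-H$, and otherwise the point where $O_u$ rises through height $-H$. Given a short arc in the lower circle, run along it and then along $q(u)$, $-\infty\le u\le u_*$, with constant angle.

The first and $n$th iterates of this path are close to the lower circle. Their angular spread is that of the short arc, since the angular velocity is constant. Both iterates are therefore small, and $s_1=\dots=s_{n-1}=1$ defines an excursion. Its trace follows the irrational rotation close to the upper circle for all but a bounded number of steps. So the lower circle feeds the upper one. The converse is symmetric. ∎

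## 5. Dimension at least four

**Proposition 7.** *If $d\ge4$ and $\chi(M)=0$, then $M$ has a balanced seed.*

We use two facts about sets definable in the o-minimal structure $\mathbb R_{\rm an}$, that is, globally subanalytic sets [DM]. They have finitely many connected components. Also, a definable family with parameter $\epsilon>0$ is topologically a product over some interval $(0,\epsilon_0)$ (Hardt triviality).

*Proof.* **A transversal ball.** Choose a nowhere vanishing field $V$, with flow $\varphi_t$. There are finitely many disjoint closed transversal discs whose interiors meet every orbit. To make a finite family disjoint, cover each successive disc by tiny discs and shift these along the flow.

Replace each disc by three parallel copies. Join the discs in a tree pattern by thin transversal bands, along arcs nowhere tangent to $V$. The result is a closed transversal $(d-1)$-ball $\Sigma$ whose interior meets every orbit in at least three distinct points. These properties are stable under small $C^1$ perturbations, so we may take $M$, $V$ and $\Sigma$ real analytic.

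Let $p$ be the first return map to $\Sigma$. Its return times are bounded above, and are greater than some $3\tau>0$. The set
$$G=\{x\in\operatorname{int}\Sigma:\ px\in\operatorname{int}\Sigma\}$$
is open, dense and definable. Let $G_1,\dots,G_m$ be its components. Choose $x_i\in G_i$ and $x_*\in G\cap pG$ so that the points $x_i$, $px_i$, $p^{-1}x_*$, $x_*$, $px_*$ are all distinct.

**Coordinates.** Identify $\Sigma$, by a definable $C^3$ diffeomorphism, with the unit ball in $\mathbb R^{d-3}\times\mathbb C$, with coordinates $(u,v)$, so that:

- all the chosen points lie on the axis $\{v=0\}$;
- near each $x_i$, the map $p$ has the form $(u,v)\mapsto(g(u),\bar v)$;
- near $p^{-1}x_*$ and $x_*$, it has the form $(u,v)\mapsto(g(u),v)$.

To do so, choose analytic chart germs at the $x_i$ and at $p^{-1}x_*$, and transport them by $p$ in the stated way. Since $d-3\ge1$, reflections in $u$ make all the germs consistently oriented. The disc theorem extends them to a diffeomorphism of the ball that agrees with the analytic parametrization near the boundary. Polynomial approximation and semialgebraic $C^3$ cutoffs make it definable without changing the germs.

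Let $\sigma_i$ and $\sigma$ be very small circles $\{u=\mathrm{const},\ |v|=\mathrm{const}\}$ centred at $x_i$ and $x_*$. Let $S$ be the union of the axis, the circle $\sigma$, and a radius joining $x_*$ to $\sigma$. It has codimension at least two in $\Sigma$.

Thicken $S$ in $\Sigma$ and round the corners, obtaining a semialgebraic family of compact neighbourhoods $P_\epsilon$ that decrease to $S$ as $\epsilon\downarrow0$. Each is a round tube about $\sigma$ with a ball attached along a boundary disc, and is $C^3$-diffeomorphic to $\mathbb T\times\mathbb D^{d-2}$.

For small $\epsilon$ and every $i$, the three sets
$$G_i\setminus P_\epsilon,\qquad G_i\setminus p^{-1}P_\epsilon,\qquad G_i\setminus(P_\epsilon\cup p^{-1}P_\epsilon)\tag{5.1}$$
are connected. Indeed, with $S$ in place of $P_\epsilon$ they are connected because of the codimension. Every path in such a limiting set lies in the corresponding set (5.1) for small $\epsilon$. So the total space of each family over any interval $(0,\epsilon_0)$ is connected. By Hardt triviality, its fibres are connected for small $\epsilon$.

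Fix such a $P=P_\epsilon$, disjoint from all $\sigma_i$, all $p\sigma_i$, and $p^{\pm1}\sigma$.

**Plates and tubes.** Obtain $K_0$ from $\Sigma$ by removing a very thin rotation-invariant neighbourhood of the axis and rounding the corners. Arrange that $K_0\cup P=\Sigma$ and that all the circles above lie in the interior of $K_0$. It is a plate with angle $\arg v/2\pi$.

Put $K_\pm=\varphi_{\pm\tau}P$. Choose plate coordinates on them that, near $\sigma$, have angle $-\arg v/2\pi$ and base depending only on $(u,|v|)$. Every leg starts and ends on one of these three plates.

Choose a thin tube from $K_0$ to $K_0$ along the legs starting on each $\sigma_i$. Along the orbits from $p^{-1}\sigma$ through $\sigma$ to $p\sigma$, choose four more:
$$K_0\to K_-\to K_0\to K_+\to K_0.$$
All these tubes are reversing. They link $K_0^{\rm out}$ to each of the three "in" circles, and $K_0^{\rm in}$ to each of the three "out" circles. So the seed from Proposition 6 will be balanced. It remains to check the hypothesis of that proposition.

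**Saturated sets.** A nonempty saturated set $E$ contains all the tubes. Let $\mathcal B=\varphi_{[-\tau,\tau]}\Sigma$. For $x\in G$, let $\ell(x)$ be the leg containing the part of the orbit from $x$ to $px$ that lies outside $\mathcal B$. The set $\mathcal E=\{x\in G:\ell(x)\subset E\}$ is closed in $G$. A path in $G$ along which neither of the conditions "$x\in P$" and "$px\in P$" changes gives a slide.

The third set in (5.1) contains $\sigma_i$, so it lies in $\mathcal E$.

Suppose $x\in G_i\cap P$ and $px\notin P$. Join $x$ to $\sigma_i$ inside the second set in (5.1), and stop at the infimum of the times outside $P$. The point reached lies in $P$ and is a limit of points of $\mathcal E$. The path up to that point gives a slide, so $x\in\mathcal E$.

The case $x\notin P$, $px\in P$ is symmetric. If both $x$ and $px$ lie in $P$, apply the same argument to a path in $G_i$ leaving $P\cap p^{-1}P$. Thus $\mathcal E=G$. Since orbits avoiding $\partial\Sigma$ are dense, $E$ contains $M\setminus\mathcal B$.

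The remaining legs lie in $\mathcal B$ over points $x\in P$. If $x\in K_0$, move it within $K_0$ to a point outside $P$ and use the same argument. If $x\notin K_0$, move it within $\Sigma\setminus K_0$ to $\partial\Sigma$. This gives a slide ending in the closure of $M\setminus\mathcal B$. Hence $E=M^\circ$. ∎

## 6. Dimension three

**Proposition 8.** *Every closed connected 3-manifold has a seed.*

*Proof.* **The vector field.** Every closed 3-manifold has an open book decomposition, by Alexander [A] in the orientable case and Berstein–Edmonds [BE] in the nonorientable case. Taking connected sums with the Hopf open book of $S^3$, we may assume that the binding has components numbered $0,\dots,k$ with $k\ge2$.

Near each component use coordinates $(\theta,r,t)$, $r<5$. Here $\theta$ runs along the binding, $(r,t)$ are polar coordinates, and $t\in\mathbb T$ labels the pages. Extend $\partial_t$ to a suspension field on the complement of the binding. Put
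$$V=\partial_t-a(r)\,r\,\partial_r,$$
where $a$ is constant near $0$, positive on $[0,2)$ and zero for $r\ge2$. The binding components are sinks.

Let $\Phi$ be the page with $\{r<1\}$ removed at component $0$ and $\{r<3\}$ removed at the others. Call its boundary circles $\partial_0,\dots,\partial_k$. For $i\ge1$ let $N_i=\{3\le r\le4\}$ be the collar of $\partial_i$.

**Systems of arcs.** A *cut system* is a finite family of disjoint proper arcs in $\Phi$, with endpoints on $\partial_1\cup\dots\cup\partial_k$, that cuts $\Phi$ into a single annulus. We take arcs to be radial in the $N_i$ and to avoid $\{r\le4\}$ at component $0$.

Any two cut systems are joined by a finite sequence of cut systems in which consecutive ones are disjoint. This follows from Hatcher's surgery argument [H], as follows. Cap off $\partial_0$, and consider more generally systems that cut the capped surface into discs. Each contains a cut system.

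If such a system meets the target system, follow a target arc from an endpoint to its first intersection, with an arc $c$. Replace $c$ by the two arcs obtained by surgery along this initial segment, and push the new system off the old one. The number of intersections with the target decreases. The complement still consists of discs: the two new arcs and $c$ bound a hexagon, and deleting $c$ glues this hexagon to a different disc. Induction proves the assertion.

For each $i\ge1$ there is also a cut system in which no arc has both ends on $\partial_i$. Choose $i'\ge1$ different from $i$. Join every other $\partial_l$, $l\ge1$, to $\partial_{i'}$, and complete the system with arcs having both ends on $\partial_{i'}$.

We can therefore place cut systems $\mathbf a_j$ on pages at cyclically ordered heights $t_j$, so that consecutive systems are disjoint when compared by the flow of $\partial_t$. The connectivity just proved lets us close the cycle across the monodromy. We can also arrange that, for each $i\ge1$, there is an index $j(i)$ such that $\mathbf a_{j(i)}$ and $\mathbf a_{j(i)+1}$ are close parallel copies of a system with no arc having both ends on $\partial_i$. Take the indices $j(i)$ at least three apart.

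**Plates and tubes.** Surround the arcs by thin open strips, radial in the collars, with disjoint closures for consecutive systems. Let $A_j$ be the annulus at height $t_j$ obtained by removing the strips of $\mathbf a_j$ from $\Phi$. Round its corners close to $r=3$, so that moving towards smaller $r$ in a collar never enters $A_j$. Give it plate coordinates agreeing with $(\theta,r)$ for $r\le4$ at component $0$.

For $i\ge1$ let $B_i$ be the annulus $\{1\le r\le4\}$ at component $i$, at a height between $t_{j(i)}$ and $t_{j(i)+1}$. Every leg starts on a plate, and ends on a plate or a sink. By construction:

**(∗)** Every arc of $\mathbf a_j$ has an endpoint on some $\partial_i$ such that $B_i$ does not lie between the heights $t_{j-1}$ and $t_{j+1}$.

In the regions $\{0<r<3\}$ the legs form finitely many connected rotation-invariant families. At component $0$ they run from $A_j$ to $A_{j+1}$ or from $A_j$ to the sink. At component $i\ge1$ they run from $B_i$ to itself or from $B_i$ to the sink. Choose a tube in each family.

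**Saturated sets.** Let $E$ be nonempty and saturated. It contains all the tubes at some binding component, and hence the whole region $\{r<3\}\cap M^\circ$ there.

If this component is $i\ge1$, taking limits at $r=3$ gives a leg incident to some $A_j$. So $E$ contains the tubes at component $0$.

Conversely, suppose $E$ contains the tubes at component $0$, and let $j=j(i)$. Since $\mathbf a_j$ and $\mathbf a_{j+1}$ are parallel, there is a path in $A_j\cap A_{j+1}$ from near $\partial_0$ to the edge $r=4$ of $N_i$. Sliding along it and taking a limit gives a leg incident to $B_i$. Thus $E$ contains the regions $\{r<3\}\cap M^\circ$ at all components.

Since $E$ is closed, it remains to treat points $(y,t)$ outside these regions, with $t_j<t<t_{j+1}$ and $t$ not the height of a plate. There $V=\partial_t$. We move $y$ and keep $t$ fixed.

*Case 1: $y\in N_i$.* Move $y$ radially to $r<3$. It stays in $B_i$ and never enters any $A_l$. The path therefore splits into finitely many slides, each ending at a limit of points of the next. Working backwards from $r<3$ gives $(y,t)\in E$.

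*Case 2: $y$ is outside the collars and in a strip of $\mathbf a_l$, where $l\in\{j,j+1\}$.* Its leg runs from $A_{l-1}$ to $A_{l+1}$. Move along the strip to the collar given by (∗). This is a slide ending in Case 1.

*Case 3: $y$ is outside the collars and in $A_j\cap A_{j+1}$.* Move it outside the collars until it first reaches the side of a strip of $\mathbf a_j$ or $\mathbf a_{j+1}$. Then follow that side to the collar given by (∗). This again is a slide ending in Case 1.

So $E=M^\circ$, and Proposition 6 applies. ∎

**Proposition 9.** *A principal circle bundle over a closed connected surface has a balanced seed.*

*Proof.* Take a Morse–Smale gradient field on the surface. Collapse a tree of gradient lines containing all the critical points to a single point $q$. All remaining orbits tend to $q$ in both directions. Apart from finitely many, they form finitely many open strips.

Insert (4.1) in a closed substrip of each strip, and slow the field down so that it is $C^1$ at $q$. Lift it horizontally using a connection that is flat near $q$, and add $\alpha$ times the generator of the circle action.

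Every orbit of the time-one map converges to the fibre over $q$. As in Proposition 6, a nonempty closed invariant set containing every tame path it meets contains the preimages of the substrips. Compact families of unmodified orbits in a strip converge uniformly to $q$, so the set contains the preimages of the whole strips. These are dense, which proves (S2). A seed with only one circle is balanced. ∎

Theorem A now follows from Theorem 4 and Propositions 7, 8 and 9.
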